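\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{notation}[subsubsection]{Notation}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\L{\mathbb L}
\def\BM{H^{BM}}\def\db{\bar\partial}
\DeclareMathOperator{\rlct}{rlct}

\begin{document}

\title{Real contact loci and Floer homology of real Milnor fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The motivic zeta functions with signs of a real polynomial are the generating series of its real contact loci. We prove that the mod $2$ Borel--Moore homology of the $n$-th contact locus is the Lagrangian Floer homology of the real Milnor fibres after $n$ half-turns of the monodromy. The singularity is arbitrary, and the proof uses no resolution. We deduce that this homology, the Fukui invariants and the real log canonical thresholds are constant in real families with constant Milnor number.
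\end{abstract}

\maketitle

\section*{Introduction}

Let $f\in\R[x_1,\dots,x_d]$, $d\ge2$, be a nonzero polynomial vanishing at the origin. For $n\ge1$ and $\epsilon=\pm1$, consider the real contact locus
$$X^\epsilon_{n,f}=\{\gamma=a_1z+\dots+a_nz^n;\ a_k\in\R^d,\ f(\gamma(z))\equiv\epsilon z^n \bmod z^{n+1}\}$$
and the zeta function $Z^\epsilon_f(T)=\sum_{n\ge1}[X^\epsilon_{n,f}]\L^{-nd}T^n$. These sets supply the main invariants used to classify real singularities. Fukui \cite{Fu} records whether they are empty, Koike and Parusi\'nski \cite{KP} take their Euler characteristics, and Fichou \cite{Fi} takes their virtual Poincar\'e polynomials.

Comte and Fichou \cite{CF} related them to the real Milnor fibres
$$F_\epsilon=\{x\in\R^d;\ f(x)=\epsilon\eta,\ |x|\le\alpha\},\qquad 0<\eta\ll\alpha\ll1 .$$
For an isolated singularity, they proved that $-\lim_{T\to\infty}Z^\epsilon_f(T)$ and $F_\epsilon$ have the same Euler characteristic, by computing both numbers on a resolution. They observed that the definition of $Z_f^\epsilon$ gives no reason for this coincidence, and that the obvious refinement by virtual Poincar\'e polynomials is false. One would therefore like to know what each set $X^\epsilon_{n,f}$ says about the Milnor fibres beyond an Euler characteristic, and why.

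Over $\C$ there is an expected answer. Denef and Loeser \cite{DL} proved that the Euler characteristic of the $n$-th contact locus is the Lefschetz number of the $n$-th power of the monodromy. Following a question of Seidel and the work of McLean \cite{ML}, Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN} conjectured that, for an isolated singularity, the compactly supported cohomology of this locus is the fixed point Floer cohomology of that power. The conjecture has been established when $n$ is the multiplicity \cite{BFLN}, for plane curves \cite{BL}, and for certain semihomogeneous singularities \cite{LH}.

The first part of this article formulates and proves a real counterpart, for all $n$ and all $f$. A real Milnor fibre has no monodromy, but it is a Lagrangian submanifold of the complex one. We can carry it by symplectic parallel transport along $n$ half-turns of the circle $|f|=\eta$. It arrives in a fibre which is again defined over $\R$, where it meets $F_{(-1)^n\epsilon}$. In Section 1 we define the Floer homology $HF_*(f,n,\epsilon)$ of this pair of Lagrangians. In Sections 2 and 3 we construct an isomorphism (Theorem \ref{main})
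$$HF_k(f,n,\epsilon)\ \simeq\ \BM_{k+n(d-1)}(X^\epsilon_{n,f};\Z/2).$$

The reason for it is the following. A chord of the parallel transport, taken extremely close to the singular fibre, can be continued outwards by holomorphic half-annuli. Their modulus is very large, so their Laurent series are almost power series. Truncating these series gives chains in a thin neighbourhood of $X^\epsilon_{n,f}$. This construction follows the pattern of the morphisms of Piunikhin, Salamon and Schwarz \cite{PSS}, of which Ganatra and Pomerleano \cite{GP} gave a logarithmic version. Cutting and pasting along spectral boundary conditions is borrowed from gauge theory \cite{KM}. The use of complex conjugation together with the monodromy to study real Milnor fibres is classical (see \cite{MP}).

The second part, Section 4, draws consequences. The Fukui invariants, the zeta functions of Koike and Parusi\'nski and the real log canonical thresholds can all be read from the groups $HF_*(f,n,\epsilon)$ (Corollary \ref{read}). We then prove that the homology of the real contact loci, and hence each of these invariants, is constant in a real family with constant Milnor number (Theorem \ref{mu}). For the threshold this is the real analogue of a theorem of Varchenko \cite{Va2}. It holds although real thresholds are not even semicontinuous in general families \cite{Va1,Ja}. The idea of applying Floer homology to such families is due to Fern\'andez de Bobadilla and Pe\l ka \cite{FP}, whose equimultiplicity theorem we recover.

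Throughout, homology has coefficients in $\Z/2$ and finite sets are counted modulo $2$. Since $X^{-1}_{n,f}=X^1_{n,-f}$, we fix $n$ and take $\epsilon=1$ in the constructions.

\tableofcontents

\section{Floer homology of real Milnor fibres}

\subsection{Milnor tubes.}
We give $\C^d$ its real scalar product $\langle\cdot,\cdot\rangle$ and the symplectic form $\omega=\langle i\,\cdot,\cdot\rangle$. Where $df_x\neq0$, let $p_x$ be the orthogonal projection onto $\ker df_x$, and let $N_x$ be the vector orthogonal to $\ker df_x$ with $df_x(N_x)=1$. Thus $v=p_x(v)+df_x(v)N_x$ and $|N_x|=1/|df_x|$.

Let $P$ be the space of polynomials $j=a_0+a_1z+\dots+a_nz^n$ with $a_k\in\R^d$. Put $m(j)=\max_{k\ge1}|a_k|$, and let $e(j)$ be the largest absolute value of the coefficients of $1,z,\dots,z^n$ in $f(j(z))-z^n$. We set
$$X=X^1_{n,f}=\{e=0,\ a_0=0\},\qquad Y=\{e=0,\ |a_0|\le2\rho\},$$
and we denote by $B$ the closed ball of radius $4\rho$ in $\C^d$.

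\begin{definition}
A \emph{tube} for $f$ is a quadruple of positive numbers $(\rho,c,h,\eta)$ such that
\begin{enumerate}
\item[(T1)] $|f(x)|\le h^2|df_x|$ for $x\in B$ with $0<|f(x)|\le\eta$;
\item[(T2)] $|p_x(x)|\ge c$ for those of these points with $|x|\ge\rho$;
\item[(T3)] $\BM_*(X)\to\BM_*(Y)$ is an isomorphism.
\end{enumerate}
We also require $h$ to be smaller than a constant $h_0(n,d,\rho,c)$, fixed in Lemma \ref{confine}.
\end{definition}

We shall often use the following fact. The product of a space with a half-open interval has no Borel--Moore homology. Hence a closed or open inclusion of locally compact semialgebraic sets whose complement is such a product induces an isomorphism.

\begin{lem}
For every small $\rho$ there is $c$ such that, for every $h<h_0$ and every sufficiently small $\eta$, the quadruple $(\rho,c,h,\eta)$ is a tube.
\end{lem}

\begin{proof}
Condition (T1) follows from the \L ojasiewicz inequality $|f|^{a}\le C|df|$, where $a<1$. By \cite{Hi}, the complex hypersurface $f^{-1}(0)$ has a stratification satisfying Thom's condition $a_f$. For small $\rho$, its strata are transverse to the spheres of radius at most $4\rho$. If (T2) failed for all $c$ and $\eta$, some limit of spaces $\ker df$, at a point $x\in f^{-1}(0)$ with $\rho\le|x|\le4\rho$, would be orthogonal to $x$. This limit contains the tangent space to the stratum of $x$, which contradicts transversality. Finally, for small $\rho$, Hardt's triviality theorem \cite[\S9.3]{BCR} applied to $|a_0|$ shows that $Y\setminus X$ is a product with $]0,2\rho]$. This gives (T3).
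\end{proof}

We fix a tube until the end of Section 3.

\subsection{Strips and their confinement.}
A path $\gamma:[0,\pi]\to\C^d$ with real endpoints extends, by $\gamma(-\theta)=\overline{\gamma(\theta)}$, to a loop with real Fourier coefficients. We always make this extension, also for scalar paths and for families of paths.

Let $\|\cdot\|$ be a rotation invariant norm, dominating the uniform norm, on the space $W^{3/4,4}(S^1)$ of traces of $W^{1,4}$ maps. Products are continuous for this norm, and so are the projections onto positive and onto negative Fourier modes. For a map $u(s,\theta)$ on a cylinder, $\|u\|_4$ denotes the supremum of its $L^4$ norms on subcylinders of length $1$. We write $\db=\partial_s+i\partial_\theta$.

\begin{definition}
A \emph{datum} on a closed interval $I$ of length at least $1$ consists of the following smooth objects.
\begin{enumerate}
\item Functions $\sigma:I\to\R$ and $\lambda:I\to[0,1]$ with $|1-\sigma'|\le2\lambda$. We put $z=\exp(\sigma(s)+i\theta)$ and require $9|z|^n\le\eta$.
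\item Functions $H=H_{s,\theta}$ on $B$ with $|dH_x-\lambda h\langle x,\cdot\rangle|\le\lambda h^2$.
\item Complex structures $J=J_{s,\theta}$ on $\ker df$, compatible with $\omega$, with $|J-i|\le h$. We require $J=i$ for $s$ outside a set $I_0$ made of at most two intervals on which $\lambda=1$.
\end{enumerate}
\end{definition}

Let $g:I\times[0,\pi]\to\C$ be real for $\theta\in\{0,\pi\}$, with $|g|\le2$. We consider maps $u$ from $I\times[0,\pi]$ to the interior of $B$ such that
\begin{equation}\label{eq}
\begin{gathered}
f(u)=z^n\exp g,\qquad u(I\times\{0,\pi\})\subset\R^d,\\
p_u(\partial_su)+Jp_u(\partial_\theta u)+\nabla H(u)=0 .
\end{gathered}
\end{equation}
Here $\nabla H$ is the gradient of $H$ along the fibres of $f$, for the metric $\omega(\cdot,J\cdot)$. This is Floer's equation for sections of the fibration pulled back by $z^n\exp g$. We denote by $b(s)\in\R^d$ the mean value of the loop $u(s,\cdot)$.

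\begin{lem}\label{confine}
The following holds for $h<h_0(n,d,\rho,c)$. Let $u$ solve \eqref{eq}, with $\|\partial_\theta u\|_4<\infty$ and $|\db g|\le q(s)$, where $q\le2$ and $\int q\le2$. If $I$ has a right end, assume that the positive modes of $u$ there have norm at most $h$. If $I$ has a left end, assume the same of the negative modes there. Then $\|du\|_4\le1$, $|u-b|\le\rho/4$, and
$$|b(s_2)|\le\max(3\rho/2,\ |b(s_1)|)+\rho/8\qquad\text{for }s_1\le s_2 .$$
If moreover $I=\R$, $\lambda=1$ and $u$ does not depend on $s$, then $|b|<3\rho/2$.
\end{lem}

\begin{proof}
The constants $C$ below depend only on $n,d,\rho$. The component of $\db u$ along $N$ is $(n(\sigma'-1)+\db g)f(u)N_u$. By (T1), its length is at most $(2n\lambda+q)h^2$. Therefore
\begin{equation}\label{dbar}
\db u=-\lambda h\,p_u(u)+E,\qquad |E|\le C\lambda h^2+qh^2+h\mathbf 1_{I_0}|\partial_\theta u| .
\end{equation}
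On maps of mean zero on $\R\times S^1$, the operator $\db$ has an inverse whose kernel decays exponentially in $s$. Apply this inverse to $\db(u-b)$, extended by zero. The result differs from $u-b$ by a bounded holomorphic map of mean zero. Such a map is determined by its positive modes at the right end and its negative modes at the left end. The Calder\'on--Zygmund and Sobolev inequalities thus give, uniformly in $I$,
$$\sup|u-b|+\|\partial_\theta u\|_4\le C(h+\|\db u\|_4).$$
For small $h$ the last term of \eqref{dbar} can be absorbed, and we get $\sup|u-b|+\|du\|_4\le Ch$.

Suppose now that $|b(s)|\ge3\rho/2$. Then (T2) applies along $u(s,\cdot)$, and
$$\langle b,p_u(u)\rangle=|p_u(u)|^2+\langle b-u,p_u(u)\rangle\ge c^2/2 .$$
Since $b'$ is the mean of $\db u$ and $|b|\le4\rho$, we obtain for small $h$
$$|b|'\le-\frac{c^2}{16\rho}\lambda h+qh^2+h\mathbf 1_{I_0}\int_0^\pi|\partial_\theta u|\,d\theta .$$
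On a unit subinterval of $I_0$, the last term has integral at most $Ch^2$, and the first term outweighs it. So the integral of the right hand side over any interval is at most $Ch^2\le\rho/8$. When $I=\R$ and $\lambda=1$, it is negative over long intervals. The last two assertions follow.
\end{proof}

\subsection{The Floer complex.}\label{complex}
A \emph{constant datum of radius $r$} is a datum independent of $s$, with $\sigma=\log r$ and $\lambda=1$. Take $g=0$. The solutions of \eqref{eq} independent of $s$ are called \emph{chords}. They are the paths $x:[0,\pi]\to B$ with real endpoints such that
\begin{equation}\label{chord}
f(x(0))=r^n,\qquad x'=in\,f(x)N_x+J\nabla H(x).
\end{equation}
Along a chord, trivialize $\ker df$ by a frame $(e_1,\dots,e_{d-1})$ which is real at both ends and satisfies $\det(e_1,\dots,e_{d-1},N)=1$. Let $\deg x$ be the Maslov index in this frame. Its sign is chosen so that strips going from $x$ at $-\infty$ to $y$ at $+\infty$ have index $\deg x-\deg y$. It is normalized so that the chord $(z^n,0,\dots,0)$ has degree $0$ when $f=x_1$ and $H=h|x|^2/2$.

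We use the following facts of exact Lagrangian Floer theory (\cite{Fl}, \cite{FHS}, \cite[\S\S8, 9, 17]{Se}).
\begin{enumerate}
\item[(F1)] For generic $H$ and $J$, chords are nondegenerate and spaces of strips are regular.
\item[(F2)] Solutions which stay in a compact set and have bounded derivatives are compact up to breaking at chords. Breaking occurs along ends or long necks where the equation does not depend on $s$.
\item[(F3)] A once broken configuration, whose two components are rigid and regular, is the limit of exactly one end of the corresponding one-dimensional space. This also holds when the length of a neck is a parameter.
\end{enumerate}

By Lemma \ref{confine}, chords and strips between chords lie in $\{|x|\le2\rho\}$ and are bounded in $W^{1,4}$ on unit subcylinders. Elliptic regularity bounds all their derivatives, so (F2) applies. Let $CF_*(r)$ be the vector space generated by the chords of a generic constant datum of radius $r$. Counting strips of index $1$ up to translation defines a differential of degree $-1$.

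A generic datum on $\R$ which is constant near both ends, with $g=0$, defines in the same way a continuation map $CF_*(r_1)\to CF_*(r_2)$. Two such data with the same ends are homotopic: first raise $\lambda$ to $1$, adding the corresponding multiple of $h|x|^2/2$ to $H$, and then interpolate $\sigma$, $H$ and $J$. Lemma \ref{confine} holds along these homotopies and for concatenations of data with $\lambda=1$. Hence continuation maps compose as usual, and \emph{each of them is an isomorphism in homology}.

\begin{definition}
We denote by $HF_*(f,n,1)$ the homology of $CF_*(r)$, and we put $HF_*(f,n,-1)=HF_*(-f,n,1)$.
\end{definition}

\begin{remark}
The vector field $in\,fN$ generates symplectic parallel transport along $\theta\mapsto r^n\exp(in\theta)$. Chords thus correspond to the points where $F_1$, transported by $n$ half-turns and moved by a small Hamiltonian isotopy, meets $F_{(-1)^n}$. After straightening by the flow \eqref{chord}, strips become pseudo-holomorphic strips in one complex fibre, with boundary on these two Lagrangians. The term $h|x|^2/2$ is the customary small positive twist near the boundary. Independence of the tube will follow from Theorem \ref{main}.
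\end{remark}

\section{From Floer chains to truncated arcs}

\subsection{Strips with free ends.}
Let $r\le1$. We now use data with $\sigma'=1-\lambda$, and with $\lambda=0$ unless $r/2<|z|<2r$. Where $\lambda=0$, the function $z$ is a holomorphic coordinate. We call $r$ the radius of the datum, and we distinguish three kinds.
\begin{enumerate}
\item[-] \emph{Incoming} data are constant of radius $r$ near $-\infty$, and have a right end at $|z|=t_+\ge16r$.
\item[-] \emph{Outgoing} data have a left end at $|z|=t_-\le r/16$, and are constant of radius $r$ near $+\infty$.
\item[-] \emph{Middle} data have both such a left end and such a right end.
\end{enumerate}
Choose monotone cut-off functions $\chi_\pm$ of $\log|z|$, with $|\chi_\pm'|\le1$. The function $\chi_-$ is $1$ for $|z|\le r/8$ and $0$ for $|z|\ge r/2$. The function $\chi_+$ is $0$ for $|z|\le2r$ and $1$ for $|z|\ge8r$. For a middle datum with $\lambda\equiv0$, we also allow $\chi_\pm$ to be replaced by $(1-\tau)\chi_\pm+\tau$, with $\tau\in[0,1]$.

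The norm of a Laurent series at a free end means the norm of its restriction to the corresponding circle.

\begin{definition}
A \emph{piece} consists of two series with real coefficients
$$g_-=\sum_{k\le0}c_kz^k,\qquad g_+=\sum_{k>0}c_kz^k,$$
of norm $<1$ at the left and at the right end respectively, and of a solution $u$ of \eqref{eq} with $g=\chi_-g_-+\chi_+g_+$. We take $g_-=0$ if there is no left end, and $g_+=0$ if there is no right end. The map $u$ is of class $W^{1,4}$ up to the free ends, and it converges to a chord at an infinite end.
\end{definition}

We have $|g|\le2$ and $\db g=\chi_-'g_-+\chi_+'g_+$. Lemma \ref{confine} can therefore be used with $q=|\chi_-'|+|\chi_+'|$.

The map $u$ is holomorphic on the collars $|z|\le r/8$ and $|z|\ge8r$. Its value at a free end is a Laurent series $\gamma=\sum a_kz^k$ with $a_k\in\R^d$. We split it as
$$\gamma=\gamma^-+\gamma^0+\gamma^+$$
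according to whether $k<0$, $0\le k\le n$ or $k>n$. Thus $\gamma^0\in P$. Since $|u|\le4\rho$, Cauchy's inequalities on the circles $|z|=r/8$ and $|z|=8r$ give
\begin{align}
m(\gamma^0)\le4\rho(8/r)^n,\quad\|\gamma^+\|&\le C(t_-/r)^{n+1}&&\text{at a left end},\label{left}\\
\|\gamma^-\|&\le Cr/t_+&&\text{at a right end}.\label{right}
\end{align}
For the same reason, $\gamma^+$ at a left end and $\gamma^-$ at a right end depend compactly on the piece. We call $\gamma^-$ at a left end, and $\gamma^+$ at a right end, the \emph{boundary values} of the piece.

\begin{lem}\label{fred}
For a given datum and a given nondegenerate limit chord, the pieces form a Banach manifold, on which the boundary values define a Fredholm map. For incoming pieces with limit $x$, its index is $\deg x+n(d-1)$.
\end{lem}

\begin{proof}
For fixed $g$, the linearization of \eqref{eq} is a Cauchy--Riemann operator on $u^*\ker df$. An element of its cokernel vanishes along a free end, hence everywhere by unique continuation. So the pieces form a manifold.

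Write a variation of $u$ as $\xi=p_u(\xi)+\zeta f(u)N_u$. On infinite ends we require $\exp(-as)\xi\in W^{1,4}$, for a small $a>0$. By nondegeneracy, this weight has no effect in the fibre direction. The first equation of \eqref{eq} linearizes to $\zeta=\chi_-\dot g_-+\chi_+\dot g_+$. We claim that this is equivalent to
\begin{equation}\label{scalar}
\db\zeta=\chi_-'\dot g_-+\chi_+'\dot g_+,
\end{equation}
where now $\dot g_-$ denotes the nonpositive part of $\zeta$ on $|z|=r/12$, and $\dot g_+$ its positive part on $|z|=12r$. Indeed, under \eqref{scalar}, the function $\zeta-\chi_-\dot g_--\chi_+\dot g_+$ is holomorphic between these circles. Each of its Fourier modes vanishes, either by construction or because of the weight. The equality then extends to the whole collars.

The right hand side of \eqref{scalar} is a compact operator in $\zeta$. If we prescribe the nonpositive modes at the left end and the positive modes at the right end, this scalar problem has index $0$ and no kernel. The scalar operator is therefore onto.

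The tangent space to the manifold of pieces is thus the kernel of a surjective operator. This operator is a compact perturbation of a Cauchy--Riemann operator on the trivial pair $(\C^d,\R^d)$, and its weighted asymptotic operator is invertible. Prescribing the boundary values is a spectral boundary condition, so the problem is Fredholm.

In the frame $(e_1,\dots,e_{d-1},N)$, which has determinant $1$, the asymptotic operator is triangular. One diagonal block is the operator of the chord in the fibre direction. The other depends on neither $f$ nor $x$. By the spectral flow formula, the index for incoming pieces is $\deg x$ plus a constant depending only on $n$ and $d$.

To find the constant, take $f=x_1$ and $H=\lambda h|x|^2/2$. The first coordinate of $\gamma$ is $z^n\exp g_+$, and it contributes $0$. In each of the other coordinates, the $k$-th Fourier coefficient solves $y'=(k-\lambda h)y$, so it decays at $-\infty$ exactly when $k\ge1$. Prescribing the modes $k>n$ leaves $n$ free parameters.
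\end{proof}

\subsection{The choice of scales.}
We first compare a loop with its truncation.

\begin{lem}\label{trunc}
For every $R$ there is a constant $C_R$ with the following property. Let $t\le1$, and let $\gamma$ be a loop on $|z|=t$ such that $|a_0|\le4\rho$, $m(\gamma^0)\le R$, $\|\gamma^+\|\le Rt^{n+1}$ and $\|\gamma^-\|\le1$. Put
$$\Delta=t+t^{-n}\big(e(\gamma^0)+\|\gamma^-\|\big).$$
Then
\begin{enumerate}
\item $\|z^{-n}f(\gamma)-1\|\le C_R\Delta$.
\end{enumerate}
Suppose moreover that $f(\gamma)=z^n\exp(g_-+g_+)$, where $g_-$ has only nonpositive modes, $g_+$ has only positive modes, and $\|g_\pm\|\le1$. Then
\begin{enumerate}
\item[(2)] $\|g_\pm\|\le C_R\Delta$, provided $C_R\Delta\le1$;
\item[(3)] $e(\gamma^0)\le C_R(t^{-n}\|\gamma^-\|+\|g_-\|)$.
\end{enumerate}
\end{lem}

\begin{proof}
With constants depending on $R$, we have
\begin{gather*}
f(\gamma)=f(\gamma^0+\gamma^+)+O(\|\gamma^-\|),\qquad f(\gamma^0+\gamma^+)=f(\gamma^0)+O(t^{n+1}),\\
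f(\gamma^0)=z^n+O(e(\gamma^0)+t^{n+1}).
\end{gather*}
This gives (1). Since $|g_-+g_+|\le2<\pi$, the function $g_-+g_+$ is the principal logarithm of $z^{-n}f(\gamma)$. Projecting onto the two sets of modes gives (2), after enlarging $C_R$.

The power series $f(\gamma^0+\gamma^+)-z^n\exp g_+$ is congruent to $f(\gamma^0)-z^n$ modulo $z^{n+1}$. Its norm is $O(\|\gamma^-\|+t^n\|g_-\|)$. The coefficient of $z^k$ in a series $\phi$ is at most $t^{-k}\|\phi\|$, and (3) follows.
\end{proof}

\begin{notation}\label{scales}
Fix $r\le1$ with $9r^n\le\eta$, and put $R_0=4\rho(8/r)^n$. Choose the positive numbers
$$1/R,\quad t,\quad\kappa,\quad\delta,\quad1/R_1,\quad t_1,\quad\kappa_1$$
in this order, each sufficiently small in terms of all the previous ones. Define the following subsets of $P$:
\begin{gather*}
W=\{m<R\},\qquad Q=\{m\le R_0\},\qquad\mathcal T=\{e\le\kappa,\ |a_0|\le2\rho\},\\
U=\{e<2\kappa,\ |a_0|<3\rho\},\qquad U_1=\{e<\kappa_1,\ |a_0|<\rho\}.
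\end{gather*}
We shall use four types of pieces.
$$\begin{array}{c|cccc}
\text{type}&\text{kind}&\text{left end}&\text{radius}&\text{right end}\\ \hline
\mathrm{I}&\text{incoming}&&\delta&t\\
\mathrm{II}&\text{outgoing}&t&r&\\
\mathrm{III}&\text{outgoing}&t_1&\delta&\\
\mathrm{IV}&\text{middle}&t_1&\delta&t
\end{array}$$
Types I and III use the same constant datum of radius $\delta$. A free end is called \emph{controlled} if
\begin{enumerate}
\item[-] $\gamma^0\in W$ and $\|\gamma^+\|\le Rt^{n+1}$, for a right end;
\item[-] $\gamma^0\in U$ and $\|\gamma^-\|\le\kappa$, for a left end at $t$;
\item[-] $\gamma^0\in U_1$ and $\|\gamma^-\|\le\kappa_1$, for a left end at $t_1$.
\end{enumerate}
\end{notation}

By Hardt's theorem, $Y\setminus W$ is a product with $[R,\infty[$, and $(\mathcal T\setminus Y)\cap W$ is a product with $]0,\kappa]$. Together with (T3) and Alexander duality, this gives
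\begin{equation}\label{dual}
\BM_k(X)\simeq\BM_k(Y\cap W)\simeq\BM_k(\mathcal T\cap W)\simeq H^{\dim P-k}(W,W\setminus\mathcal T).
\end{equation}

\begin{prop}\label{apriori}
A piece of one of these four types whose free ends are controlled satisfies $|u|\le7\rho/2$ and $\|g_\pm\|\le1/2$. If it has a right end, then $\gamma^0\in\mathcal T$ at that end.
\end{prop}

\begin{proof}
The positive modes at a right end have norm $O(Rt)\le h$. The negative modes at a left end have norm at most $\kappa\le h$. So Lemma \ref{confine} applies. Initially $|b|<3\rho$ in type II, and $|b|<3\rho/2$ in the other types. This gives the bound on $u$, and $|a_0|\le2\rho$ at a right end.

At a left end at $t$, the estimates \eqref{left} allow us to apply Lemma \ref{trunc}(2) with the constant $R$. We get $\|g_-\|\le C_R(t+3t^{-n}\kappa)\le1/2$. At a left end at $t_1$, we get in the same way
$$\|g_-\|\le C_{R_1}(t_1+2t_1^{-n}\kappa_1)\le\delta .$$
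This last bound also holds on $|z|=t$, because $g_-$ has no positive modes.

At a right end we have $f(\gamma)=z^n\exp(\tau g_-+g_+)$ for some $\tau\in[0,1]$. By \eqref{right} and Lemma \ref{trunc}(3),
$$e(\gamma^0)\le C_R(Ct^{-n-1}\delta+\delta)\le\kappa .$$
Thus $\gamma^0\in\mathcal T$, and Lemma \ref{trunc}(2) now gives $\|g_+\|\le1/2$.
\end{proof}

\begin{remark}\label{compact}
Consequently (F2) and (F3) apply to pieces with controlled ends. Consider a sequence of such pieces whose boundary values converge, and whose truncations $\gamma^0$ converge in $W$, $U$ or $U_1$. The remaining modes subconverge by Cauchy's inequalities. The series $g_\pm$ then subconverge, since they are recovered from $\log(z^{-n}f(\gamma))$. Lemma \ref{confine} and elliptic regularity give subconvergence in the interior. By Proposition \ref{apriori}, the limit still satisfies the open conditions $|u|<4\rho$ and $\|g_\pm\|<1$.

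So compactness fails only by breaking, in the region where the datum is constant and $g=0$. The gluing construction takes place in the same region. Outside it, this construction uses only a right inverse of the linearized Fredholm problem.
\end{remark}

\subsection{The morphism.}
In what follows, all prescribed boundary values are chosen very small with respect to the scales of Notation \ref{scales}. They are also chosen to be regular values of the Fredholm maps involved, which is possible by the Sard--Smale theorem. Singular homology is computed with smooth simplices which, together with their faces, are transverse to the maps under consideration.

Fix a boundary value $v^+$. For a chord $x$ of radius $\delta$, let $M(x)$ be the set of pieces of type I with limit $x$, such that $\gamma^+=v^+$ and $\gamma^0\in W$. By Lemma \ref{fred} and Proposition \ref{apriori}, it is a manifold of dimension $\deg x+n(d-1)$, which $\gamma^0$ maps into $\mathcal T\cap W$.

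For a simplex $S$ in $W$ of complementary dimension, put
$$\phi_x(S)=\#(M(x)\times_PS).$$
This number is finite by Remark \ref{compact}, and it vanishes if $S$ avoids $\mathcal T$. If $S$ has one more dimension, the ends of the fibre product come from the faces of $S$ and from strips breaking off at $-\infty$. So the coboundary of $\phi_x$ is $\phi_{\partial x}$. Using \eqref{dual}, we obtain a morphism
$$\Phi:HF_k(f,n,1)\longrightarrow\BM_{k+n(d-1)}(X).$$

\section{The isomorphism}

\subsection{Statement and injectivity.}

\begin{thm}\label{main}
Let $f\in\R[x_1,\dots,x_d]$, $d\ge2$, be a nonzero polynomial with $f(0)=0$, and let $n\ge1$. For every tube, $\Phi$ is an isomorphism. Hence, for $\epsilon=\pm1$ and all $k$,
$$HF_k(f,n,\epsilon)\simeq\BM_{k+n(d-1)}(X^\epsilon_{n,f};\Z/2).$$
\end{thm}

Injectivity rests on a lemma which factors a continuation map through truncated arcs. Fix a boundary value $v^-$. For a chord $y$ of radius $r$, let $M'(y)$ be the manifold of pieces of type II with limit $y$, such that $\gamma^-=v^-$ and $\gamma^0\in U$. By \eqref{left}, $\gamma^0$ maps it into $Q\cap U$. For a very small generic $v^0\in P$, let
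$$D=\{(j,j+v^0)\}\subset W\times U .$$
Define $\Psi:CF_*(\delta)\to CF_*(r)$ by counting the zero-dimensional fibre products:
$$\Psi(x)=\sum_y\#\big((M(x)\times M'(y))\times_{P\times P}D\big)\,y .$$

\begin{lem}\label{factor}
The map $\Psi$ is chain homotopic to a continuation map.
\end{lem}

\begin{proof}
Take a piece of type I and a piece of type II, with values $\gamma_1$ and $\gamma_2$ on $|z|=t$. For $\tau\in[0,1]$, impose
\begin{equation}\label{match}
\gamma_1^+=\tau\gamma_2^++v^+(\tau),\qquad\gamma_2^0=\gamma_1^0+v^0(\tau),\qquad\gamma_2^-=\tau\gamma_1^-+v^-(\tau).
\end{equation}
Here $v(\tau)$ is a very small generic path from $(v^+,v^0,v^-)$ to $0$. The terms $\gamma_2^+$ and $\gamma_1^-$ are compact, so this is a family of Fredholm problems.

Both ends are automatically controlled. Indeed, \eqref{left} gives $m(\gamma_1^0)\le R_0+1<R$ and $\|\gamma_1^+\|\le Rt^{n+1}$. By Proposition \ref{apriori}, $\gamma_1^0$ then lies in the compact set $\mathcal T\cap\{m\le R_0+1\}$. Hence $\gamma_2^0$ lies in a compact subset of $U$. Finally $\|\gamma_2^-\|\le\kappa$ by \eqref{right}. By Remark \ref{compact}, the counts at $\tau=0$ and at $\tau=1$ define chain homotopic maps. The first of these is $\Psi$.

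For $\tau=1$ we have $\gamma_1=\gamma_2$, so the two maps join holomorphically. On the common circle $\exp g_+=\exp g_-$, hence $g_+=g_-$. These series have no mode in common, so both vanish. The solutions are therefore exactly the solutions of \eqref{eq} on $\R\times[0,\pi]$ for the concatenated datum, with $g=0$.

These continuation strips are regular for a generic choice of $H$ in the data of types I and II. They are then regular for \eqref{match} as well, since $\dot g_+-\dot g_-$ solves the component along $N$ of the linearized matching condition. The map at $\tau=1$ is thus a continuation map.
\end{proof}

\begin{proof}[Proof of the injectivity of $\Phi$]
Let $\xi$ be a cycle of $CF_*(\delta)$ with $\Phi[\xi]=0$, and let $\zeta$ be a cocycle of $CF_*(r)$ of the same degree. View both as sums of chords, and write $M(\xi)$ and $M'(\zeta)$ for the corresponding disjoint unions.

Counting fibre products of simplices with $M(\xi)\times M'(\zeta)$ defines a cochain of the pair
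$$\big(W\times U,\ (W\times U)\setminus(\mathcal T\times Q)\big).$$
It is a cocycle, because broken configurations cancel in each factor. Its value on a product $S\times S'$ of relative cycles of $(W,W\setminus\mathcal T)$ and $(U,U\setminus Q)$ is a multiple of $\phi_\xi(S)$, which is zero. By the K\"unneth formula, it vanishes on all relative cycles.

The submanifold $D$ is closed in $W\times U$, and it meets $\mathcal T\times Q$ in a compact set. It therefore defines a relative cycle, on which our cocycle takes the value $\zeta(\Psi\xi)$. Thus $\zeta(\Psi\xi)=0$ for every $\zeta$, and $\Psi\xi$ is a boundary. By Lemma \ref{factor} and \S\ref{complex}, $\xi$ is a boundary.
\end{proof}

\subsection{Surjectivity.}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $\alpha\in\BM_*(X)$. Represent its image in $H_*(X,X\cap\{m>R_1\})$ by a finite chain. Move this chain slightly, to a generic smooth chain $\Gamma$ in $U_1$ with boundary in $\{m>R_1\}$. Since $U_1\subset\mathcal T$ and $R_1>R$, the isomorphism \eqref{dual} sends $\alpha$ to the class given by intersection with $\Gamma$.

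Fix a boundary value $v_1^-$ on $|z|=t_1$. Let $M''(x)$ be the manifold of pieces of type III with limit $x$, such that $\gamma^-=v_1^-$ and $\gamma^0\in U_1$. Counting zero-dimensional fibre products, put
$$\xi=\sum_x\#(\Gamma\times_PM''(x))\,x\ \in CF_*(\delta).$$
By \eqref{left}, the image of $M''(x)$ avoids $\partial\Gamma$. The one-dimensional fibre products therefore show that $\partial\xi=0$. We claim that $\Phi[\xi]=\alpha$. It suffices to prove that
\begin{equation}\label{goal}
\phi_\xi(S)=\Gamma\cdot S
\end{equation}
for every generic relative cycle $S$ of $(W,W\setminus\mathcal T)$ of dimension complementary to that of $\Gamma$.

Choose data of type IV depending on a parameter $\ell\in[0,\infty[$ as follows. For large $\ell$, join the data of types III and I along a constant neck of length $\ell$. As $\ell$ decreases, first shorten the neck and deform $J$ to $i$. Next decrease $\lambda$ and $H$ to zero, keeping $\sigma'=1-\lambda$. Finally raise $\chi_-$ and $\chi_+$ to the constant function $1$, reached at $\ell=0$.

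Consider the pairs made of a value of $\ell$ and a piece whose left and right ends $\gamma_1$, $\gamma_2$ satisfy
$$\gamma_1^-=v_1^-,\qquad\gamma_1^0\in\Gamma,\qquad\gamma_2^0\in S,\qquad\gamma_2^+=v^+ .$$
The two middle conditions are understood as fibre products with simplices. This space has dimension $1$. Its pieces have controlled ends, so Remark \ref{compact} applies.

The faces of the simplices contribute nothing to its boundary. Indeed, interior faces cancel, $\partial\Gamma$ is avoided by \eqref{left}, and $\partial S$ is avoided because $\gamma_2^0\in\mathcal T$. By (F3), the number of ends with $\ell\to\infty$ is
$$\sum_x\#(\Gamma\times_PM''(x))\ \#(M(x)\times_PS)=\phi_\xi(S).$$

For $\ell=0$, the map $u$ is holomorphic on the whole annulus $t_1\le|z|\le t$. Hence
$$u=v_1^-+j+v^+,\qquad j=\gamma_1^0=\gamma_2^0\in U_1\cap W .$$
Conversely, every $j\in U_1\cap W$ gives a piece in this way. By Lemma \ref{trunc}(1), $z^{-n}f(u)$ is close to $1$ on both boundary circles. By the maximum principle, it is close to $1$ on the annulus. Its logarithm therefore splits as $g_-+g_+$, with $g_\pm$ small. The number of boundary points at $\ell=0$ is thus $\Gamma\cdot S$. This proves \eqref{goal}.
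\end{proof}

\begin{remark}
The semialgebraic loci $X^{>}_{n,f}$ and $X^{<}_{n,f}$ of \cite{CF} prescribe only the sign of the leading coefficient. Rescaling $z$ identifies them with $X^{\pm1}_{n,f}\times\R_{>0}$. Theorem \ref{main} therefore computes their homology too, with a further shift by one.
\end{remark}

\section{Zeta functions and families with constant Milnor number}

\subsection{Invariants read from the Floer homology.}
Let $\rlct^\epsilon(f)$ be the supremum of the numbers $a$ such that $|f|^{-a}$ is integrable on $\{\epsilon f>0\}$ near $0\in\R^d$. The real log canonical threshold of $f$ is the smaller of these two numbers.

\begin{cor}\label{read}
Let $k_n^\epsilon$ be the largest $k$ such that $HF_k(f,n,\epsilon)\ne0$, or $-\infty$ if there is none.
\begin{enumerate}
\item There is a real analytic arc $\gamma$ at $0$ with $f(\gamma(z))=\epsilon z^n+\cdots$ if and only if $HF_*(f,n,\epsilon)\ne0$. In that case $\dim X^\epsilon_{n,f}=k^\epsilon_n+n(d-1)$.
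\item The realization of $Z^\epsilon_f$ by the Euler characteristic with compact supports is $\sum_{n\ge1}\chi(HF_*(f,n,\epsilon))\,(-T)^n$.
\item One has $\rlct^\epsilon(f)=1-\limsup_n k_n^\epsilon/n$.
\end{enumerate}
\end{cor}

\begin{proof}
A nonempty real algebraic set has a nonzero fundamental class modulo $2$ \cite[Ch.~11]{BCR}, which gives (1). Assertion (2) follows from $\chi_c(\L)=-1$.

For (3), take a resolution with divisors $E_i$ and numerical data $(N_i,\nu_i)$. Let $\mathcal K$ index the divisors which make up the preimage of $0$. By \cite{CF},
$$Z^\epsilon_f(T)=\sum_{I\cap\mathcal K\ne\emptyset}(\L-1)^{|I|-1}[\widetilde E_I^{0,\epsilon}]\prod_{i\in I}\frac{\L^{-\nu_i}T^{N_i}}{1-\L^{-\nu_i}T^{N_i}} .$$
The real points of $\widetilde E^{0,\epsilon}_I$ form a finite covering of the part of the stratum $E_I^0$ adherent to $\{\epsilon f>0\}$. Apply the virtual Poincar\'e polynomial. Its degree is the dimension and its leading coefficient is positive, so
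$$k_n^\epsilon=n+d-1-\min\sum_{i\in I}l_i\nu_i .$$
The minimum is taken over the sets $I$ meeting $\mathcal K$ with $\widetilde E^{0,\epsilon}_I(\R)\ne\emptyset$, and over the integers $l_i\ge1$ with $\sum l_iN_i=n$. Hence $1-\limsup k^\epsilon_n/n$ is the least ratio $\nu_i/N_i$ for $i$ in such a set $I$. This is the expression of $\rlct^\epsilon(f)$ on a resolution \cite[\S1]{Ja}.
\end{proof}

\subsection{Families with constant Milnor number.}
Let $(f_\tau)$ be a family of real polynomials of bounded degree, vanishing at $0$, whose coefficients are analytic functions of $\tau$ in an interval.

\begin{thm}\label{mu}
Assume that the complex Milnor number of $f_\tau$ at $0$ is finite and independent of $\tau$. Then the graded spaces $\BM_*(X^\epsilon_{n,f_\tau};\Z/2)$ are independent of $\tau$, for all $n$ and $\epsilon$. So are the Fukui invariants with signs, the dimensions of the contact loci, the series $\chi_c(Z^\epsilon_{f_\tau})$ and the thresholds $\rlct^\epsilon(f_\tau)$.
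\end{thm}

\begin{proof}
By Corollary \ref{read}, it is enough to prove the first assertion for fixed $n$, for $\epsilon=1$ and for $\tau$ near $0$. We look for a tube common to all these $f_\tau$.

Choose $\rho$ so small that $f_0$ has no critical point in $B\setminus\{0\}$, and that $f_0^{-1}(0)$ is transverse to all spheres of radius at most $4\rho$. By conservation of the Milnor number, $f_\tau$ has no critical point in $B\setminus\{0\}$ either. Condition (T2) holds uniformly in $\tau$ by compactness.

By the theorem of L\^e and Saito \cite{LS}, constancy of the Milnor number implies $|\partial_\tau f_\tau|\le C|df_\tau|$ near $(x,\tau)=(0,0)$. The \L ojasiewicz inequality for the function $(x,\tau)\mapsto f_\tau(x)$ then gives $|f_\tau|^a\le C'|df_\tau|$ near this point, with $a<1$. On the rest of $B$, the function $|df_\tau|$ is bounded below. So (T1) holds uniformly when $\eta$ is small.

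To check (T3), put
$$A_\tau=\{x\in\R^d;\ |x|\le2\rho,\ |f_\tau(x)|\le\eta\},\qquad V_\tau=A_\tau\cap f_\tau^{-1}(0).$$
By (T1), (T2) and Ehresmann's theorem, $A_\tau\setminus V_\tau$ is a trivial fibration over each of $]0,\eta]$ and $[-\eta,0[$. Thus $V_\tau$ and $A_\tau$ have the same homology. For small $\tau$, the manifolds with corners $A_\tau$ and $A_0$ are homeomorphic. Since $V_0$ is a cone, $V_\tau$ is acyclic, and so $\BM_*(V_\tau\setminus\{0\})=0$.

Above a point $a_0$ of $V_\tau\setminus\{0\}$, the equations of $Y$ impose one nontrivial affine condition on each of $a_1,\dots,a_n$ in turn. Hence $Y\setminus X$ is an iterated affine bundle over $V_\tau\setminus\{0\}$. By the Thom isomorphism it has no Borel--Moore homology, which proves (T3).

Now fix a radius $r$ and a generic constant datum for $f_0$, and extend it smoothly in $\tau$. By Lemma \ref{confine}, all chords and strips stay in a fixed compact set, on which the $f_\tau$ are submersions. Nondegenerate chords and regular strips of index $1$ persist for small $\tau$ by the implicit function theorem. By (F2), no new ones appear. The graded complexes of $f_\tau$ and $f_0$ are therefore isomorphic, and Theorem \ref{main} concludes the proof.
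\end{proof}

\begin{remark}
The multiplicity of $f$ is the least $n$ such that $X^1_{n,f}$ or $X^{-1}_{n,f}$ is nonempty. It is therefore constant in the families of Theorem \ref{mu}. If $(f_\tau)$ is a family of complex polynomials with constant Milnor number $\mu$, then $\operatorname{Re}f_\tau$ is a real family on $\R^{2d}$. It has constant Milnor number $\mu^2$ and the same multiplicities as $f_\tau$. We thus recover the equimultiplicity theorem of \cite{FP} for these families.
\end{remark}

\begin{remark}
Theorem \ref{main} determines the degree of the virtual Poincar\'e polynomial of $X^\epsilon_{n,f}$ and its value at $-1$. The whole polynomial depends on the real weight spectral sequence, about which our construction says nothing. In particular, we do not prove that it is constant in the families of Theorem \ref{mu}.
\end{remark}

\begin{example}
Take $f(x,y)=xy$, the function used in \cite{CF} to show that the motivic and set-theoretic Milnor fibres differ. We compute both sides of Theorem \ref{main}.

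An arc of $X^1_{n,f}$ has the form $(az^k+\cdots,\ a^{-1}z^{n-k}+\cdots)$, with $1\le k\le n-1$ and $a\in\R^*$. The other $n$ coefficients are free. So $X^1_{n,f}$ is the union of $2(n-1)$ disjoint copies of $\R^{n+1}$.

Take $J=i$ and $H=h(|x|^2+|y|^2)/2$. The flow \eqref{chord} preserves $|x|$ and $|y|$, and it turns $x$ with angular speed
$$\frac n2-\Big(\frac n2-h\Big)\frac{|x|^2-|y|^2}{|x|^2+|y|^2}.$$
Along each of the two real branches of $xy=r^n$, this speed varies monotonically between $h$ and $n-h$. The endpoint at $\theta=\pi$ is real exactly when the speed is an integer $k$. For small $r$ there are therefore $2(n-1)$ chords, all nondegenerate. They are the restrictions to $|z|=r$ of monomial arcs $(az^k,a^{-1}z^{n-k})$, one in each component of $X^1_{n,f}$. By Theorem \ref{main}, they all have degree $1$ and the differential vanishes.
\end{example}

\end{document}
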